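# Metric limits of positive scalar curvature: flexibility of distance and rigidity of volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of dimension at least three that admits positive scalar curvature, every length metric inducing the topology is a uniform limit of distance functions of positive scalar curvature metrics. If the limit is smooth and the volumes also converge, however, then scalar curvature lower bounds pass to the limit, in every dimension. For spin manifolds, and hence for all oriented three-manifolds, the same holds under volume-preserving intrinsic flat convergence.

## 1. Introduction

Throughout, $M$ is a closed connected $n$-manifold. We write $R(g)$ for the scalar curvature of $g$ and $d_g$ for its distance function.

### Previous results

Lee and Topping [LT] proved that for $n\ge4$, every continuous metric $h$ conformal to the round metric on $S^n$ is the limit of a uniformly bi-Lipschitz sequence $g_i$ with $R(g_i)>0$, in the sense that $d_{g_i}\to d_h$ uniformly. They proved an analogue on tori with $R(g_i)>-1/i$. Kazaras and Xu [KX, §1.3.2] extended this to closed three-manifolds: if $R(g_0)>\kappa$ and $f<0$, then $e^{2f}g_0$ is such a limit of metrics with $R>\kappa$. In these results the limit is conformal to the background metric.

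In the opposite direction, lower bounds on $R$ pass to smooth limits under $C^0$ convergence of metric tensors, by Gromov [G1] and Bamler [B]. The strongest results I know for the weaker types of convergence considered here are the following.

* In dimension three, Mazurowski and Yao [MY1] proved that lower bounds persist if there are smooth surjective $(1+o(1))$-Lipschitz maps to the limit and the volumes converge.
* In dimension three, they proved in [MY2] that $R\ge 0$ persists under uniformly bi-Lipschitz convergence in measure. In higher dimensions Lee [L] proved this for bi-Lipschitz constants close to $1$.

Intrinsic flat convergence alone does not preserve lower bounds [G2, KS].

### New results

The first theorem removes the conformal restriction and identifies all limits.

**Theorem A.** *Let $n\ge3$.*

1. *Let $\kappa\in C^0(M)$ and let $g_0$ be a smooth metric with $R(g_0)>\kappa$. For every continuous Riemannian metric $h<g_0$ there are smooth metrics $g_i$ with*
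$$R(g_i)>\kappa,\qquad h<g_i<g_0,\qquad d_{g_i}\to d_h\ \text{uniformly},\qquad g_i\to g_0\ \text{in measure}.$$
2. *Suppose $M$ admits positive scalar curvature. A metric $d$ inducing the topology of $M$ is a uniform limit of distances $d_{g_i}$ with $R(g_i)>0$ if and only if $d$ is a length metric.*

Part 1 contains the quoted theorem of Kazaras and Xu. Taking $g_0$ to be a large multiple of a round or flat metric, it gives both theorems of [LT], with their bi-Lipschitz bounds, for every continuous Riemannian metric $h$ and every $n\geq 3$.

In part 1 the volume drops in the limit. The second theorem shows that no construction can avoid this when $R(h)\ge\kappa$ fails.

**Theorem B.** *Let $n\geq 2$ and $\kappa\in C^0(M)$. Let $h,g_i$ be smooth metrics on $M$ with $R(g_i)\ge\kappa-o(1)$ and $\limsup\operatorname{Vol}(g_i)\le\operatorname{Vol}(h)$. Assume one of the following:*

* *(a) $d_{g_i}\ge d_h-o(1)$ uniformly on $M\times M$;*
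* *(b) $g_i\to h$ in measure, and $g_i\ge C^{-1}h$ for a constant $C$.*

*Then $R(h)\ge\kappa$.*

In particular, if $R(h)<0$ somewhere, there is $\varepsilon>0$ such that
$$R(g)\ge-\varepsilon\quad\text{and}\quad d_g\ge d_h-\varepsilon\qquad\Longrightarrow\qquad \operatorname{Vol}(g)\ge\operatorname{Vol}(h)+\varepsilon .$$

Theorem B has no topological hypothesis. Case (a) assumes no comparison of metric tensors, and it includes "volume above distance below" convergence in all dimensions. Case (b) answers the bi-Lipschitz form of Gromov's question on convergence in measure [G2, §3.1.3] in all dimensions.

The topology may also vary along the sequence.

**Theorem C.** *Let $(M_i,g_i)$ be closed connected spin $n$-manifolds with $R(g_i)\ge\kappa-o(1)$, where $\kappa\in\mathbb R$. Suppose they converge in the intrinsic flat sense to a smooth closed connected oriented Riemannian $n$-manifold $(N,h)$, and $\operatorname{Vol}(g_i)\to\operatorname{Vol}(h)$. Then $R(h)\ge\kappa$.*

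Gromov conjectured that $R\geq0$ is preserved under $(\alpha,\beta)$-convergence, which implies intrinsic flat convergence. He noted that volume convergence might have to be assumed (see [G2, §6.8] and [MY1, Conjecture 4]; related conjectures are in [S]). Theorem C proves this form of the conjecture for spin manifolds, and therefore completely in dimension three. I do not remove the spin assumption for $n\geq4$, and Theorems B and C do not treat singular limits.

### Methods

The construction for Theorem A is a version of the drawstrings of [LNN, LT, KX], performed in many small steps. The idea of shortening a network of curves comes from [LT].

Theorems B and C use a twisted Dirac operator as in Llarull [Ll], Witten's deformation [W], and a potential that grows near the boundary as in [C, CZ]. The difficulty is that a harmonic spinor may concentrate on a set of small volume where the geometry is uncontrolled. In related stability results, such as [HZ], this is handled by assuming a Poincaré inequality. The main new ingredient here is Proposition 4.1, which constructs an extra potential that prevents the concentration without such an assumption.

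## 2. Proof of Theorem A

In this section $n\ge3$. An *arc* is a smoothly embedded compact interval. Two metrics *agree along* an arc $\Gamma$ if they agree on all of $T_xM$ for each $x\in\Gamma$.

**Lemma 2.1.** *There are $s_0,C_0>0$, depending only on $n$, with the following property. Let $g,k$ be smooth metrics with $|k-g|_g<s\le s_0$ along an arc $\Gamma$. Let $O$ be a neighbourhood of $\Gamma$ and let $\varepsilon>0$. Then there is a smooth metric $\tilde g$, equal to $g$ outside $O$ and to $k$ along $\Gamma$, with*
$$|\tilde g-g|_g\le C_0s,\qquad R(\tilde g)\ge R(g)-\varepsilon .$$

*Proof.* Prolong $\Gamma$ slightly and use its normal exponential map. This gives coordinates $(t,y)\in I\times\{|y|<2r_*\}$, with $y\in\mathbb R^{n-1}$ and $r_*<1/2$, on a relatively compact subset of $O$. Here $\Gamma=I_0\times\{0\}$ with $I_0\subset I$ compact. Writing $g_E$ for the Euclidean metric, we may assume
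$$g=g_E+q,\qquad q(t,0)=0,\qquad |q|\le s,$$
and $|k-g_E|<s$ on $I\times\{0\}$. Put $r=|y|$.

Choose $a\in C_c^\infty(I)$ with $|a|\le s$ and $e^{2a}=k(\partial_t,\partial_t)$ on $I_0$. Choose $\vartheta\in C_c^\infty(I;[0,1])$ equal to $1$ on $I_0\cup\operatorname{supp}a$.

*Step 1: the tangential component.* Let $\nu=n-2$. The metric $G=e^{2v}dt^2+e^{2w}|dy|^2$ has scalar curvature
$$\begin{aligned}R(G)={}&-e^{-2w}\big(2\Delta_y(v+\nu w)+2|\nabla_yv|^2+2(\nu-1)\nabla_yv\cdot\nabla_yw+\nu(\nu-1)|\nabla_yw|^2\big)\\&-(n-1)e^{-2v}\big(2w_{tt}+nw_t^2-2v_tw_t\big).\end{aligned}$$
Take $w=(\psi-v)/\nu$. For bounded $v,\psi$ this gives, with a dimensional constant $c_n$,
$$R(G)\ge e^{-2w}\big(-2\Delta_y\psi-c_n|\nabla_yv|^2-c_n|\nabla_y\psi|^2\big)-C\big(|v_{tt}|+|\psi_{tt}|+v_t^2+\psi_t^2\big).\tag{2.1}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\Psi$ on $[0,\infty)$ by $\Psi(0)=0$, with $\Psi'(\ell)=e^{-1/(3-\ell)}$ for $\ell<3$ and $\Psi'=0$ for $\ell\ge3$. Then $\Psi''<0$ on $[0,3)$ and $(\Psi')^2\le9|\Psi''|$. Choose $b=b(n)$ with $c_n(\chi')^2\le b|\Psi''|$, and require $18c_nbs_0^2\le1$.

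For large $\lambda$, put $\ell=\lambda^{-1}\log(1/r)$ and $\tilde r=(r^2+e^{-6\lambda})^{1/2}$. Set
$$v=a(t)\chi(\ell),\qquad \psi=\psi_1+\psi_2,\qquad \psi_1=b\,a(t)^2\Psi(\ell),\qquad\psi_2=-\lambda^{-1/2}\vartheta(t)\tilde r .$$
These functions are smooth, because $v$ and $\psi_1$ do not depend on $y$ when $r\le e^{-3\lambda}$. We have
$$\Delta_y\Psi(\ell)=\frac{\Psi''}{\lambda^2r^2}-\frac{(n-3)\Psi'}{\lambda r^2},\qquad \Delta_y\tilde r\ge\frac1{\tilde r}.$$
The choices of $b$ and $s_0$ therefore give
$$-2\Delta_y\psi_1\ge c_n|\nabla_yv|^2+2c_n|\nabla_y\psi_1|^2,\qquad-\Delta_y\psi_2\ge\lambda^{-1/2}\vartheta/\tilde r.\tag{2.2}$$

In the rest of this step, $C$ is independent of $\lambda$. Let $z$ be $v$ or $\psi_1$. Then $z$, $z_t$ and $z_{tt}$ are bounded by $C\vartheta\min(1,\ell)\le C\vartheta/(\lambda\tilde r)$. Differentiating also in $y$, we get
$$\begin{aligned}|z|+|\partial z|+|z_{tt}|+z_t^2+r|\partial z|^2+r|\partial^2z|&\le C\vartheta/(\lambda\tilde r),\\ |\psi_2|+|\partial\psi_2|+|\partial_t^2\psi_2|+r|\partial^2\psi_2|&\le C\lambda^{-1/2}.\end{aligned}\tag{2.3}$$

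Scalar curvature is a sum of terms linear in second derivatives and terms quadratic in first derivatives, with coefficients depending smoothly on the metric. Since $|q|\le Cr$,
$$|R(G+q)-R(G)-R(g)|\le C\big(|G-g_E|+|\partial G|+r|\partial G|^2+r|\partial^2G|\big).$$
Together with (2.1)–(2.3), this yields for large $\lambda$
$$R(G+q)-R(g)\ge\frac{\vartheta}{\tilde r}\big(C^{-1}\lambda^{-1/2}-C\lambda^{-1}\big)-C\lambda^{-1/2}\ge-C\lambda^{-1/2}.$$

Fix a smooth cutoff $\omega$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Put $g'=g+\omega(r/r_*)(G-g_E)$. On $\{r\ge r_*\}$ we have $G\to g_E$ in $C^2$. So for large $\lambda$,
$$R(g')\ge R(g)-\varepsilon/2,\qquad|g'-g|\le C(n)s,\qquad g'(\partial_t,\partial_t)=k(\partial_t,\partial_t)\ \text{ along }\Gamma .$$

*Step 2: the other components.* At $(t,0)$, apply Gram–Schmidt to $(\partial_t,\partial_{y_1},\dots,\partial_{y_{n-1}})$, once for $k$ and once for $g'$. Let $A(t)$ map the first frame to the second. Then $A^*g'=k$ and $|A-\mathrm{Id}|\le C(n)s$, and $A\partial_t=\partial_t$ on $I_0$. For small $\tau>0$ define
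$$\Xi(t,y)=(t,y)+\vartheta(t)\,\omega(r/\tau)\,(A(t)-\mathrm{Id})(0,y).$$
We have $|d\Xi-\mathrm{Id}|\le C(n)s+O(\tau)$. If $s_0$ and $\tau$ are small, $\Xi$ is therefore a diffeomorphism supported in the chart. It fixes $\Gamma$ pointwise, has differential $A$ there, and moves points by $O(\tau)$. Since $R(\Xi^*g')\ge R(g)\circ\Xi-\varepsilon/2$, the metric $\tilde g=\Xi^*g'$ works for small $\tau$. ∎

**Proposition 2.2.** *Let $k_0,k_1$ be smooth metrics, $\Gamma$ a finite disjoint union of arcs, $O$ a neighbourhood of $\Gamma$, and $\varepsilon>0$. Put $k_\tau=(1-\tau)k_0+\tau k_1$. There is a smooth metric $g$ such that:*

* *$g=k_0$ outside $O$, and $g=k_1$ along $\Gamma$;*
* *$R(g)\ge R(k_0)-\varepsilon$;*
* *at each point, $|g-k_\tau|_{k_0}<\varepsilon$ for some $\tau\in[0,1]$.*

*Proof.* Take a large integer $P$ and start with $g^{(0)}=k_0$. Suppose $g^{(j)}=k_{j/P}$ along $\Gamma$. Choose a neighbourhood $O_j\subset O$ of $\Gamma$ on which $|g^{(j)}-k_{j/P}|<1/P$. Apply Lemma 2.1 in disjoint neighbourhoods of the arcs inside $O_j$, with target $k_{(j+1)/P}$, with $s=C/P$, and with curvature loss $\varepsilon/P$.

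The result $g^{(j+1)}$ equals $g^{(j)}$ outside $O_j$. On $O_j$ it is within $C'/P$ of $k_{j/P}$, where $C'$ is independent of $j$ and $P$. So $g=g^{(P)}$ works for large $P$. ∎

*Proof of Theorem A(1).* Fix $\varepsilon>0$. Choose $\eta\in(0,\varepsilon)$ so small that $k_0=(1-\eta)g_0$ satisfies $k_0>h$ and $R(k_0)>\kappa$. Choose a smooth $k_1$ with $h<k_1<g_0$ and $d_{k_1}\le d_h+\varepsilon$.

Take a finite set that is $\varepsilon$-dense for $d_{g_0}$, and join each pair of its points by a minimizing $k_1$-geodesic. As $n\ge3$, we can perturb these geodesics to disjoint arcs, changing their endpoints and lengths by less than $\varepsilon$. Apply Proposition 2.2 to these arcs, in a neighbourhood of $g_0$-volume less than $\varepsilon$.

If the tolerance in that proposition is small enough, the resulting $g$ satisfies $R(g)>\kappa$ and $h<g<g_0$. Travelling to the appropriate arc and along it gives $d_h\le d_g\le d_h+8\varepsilon$. Let $\varepsilon\to0$. ∎

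For part 2 we need to approximate length metrics by Riemannian ones. Such results go back to Ferry and Okun [FO]. We include a proof of the form we use.

**Lemma 2.3.** *Every length metric $d$ inducing the topology of $M$ is a uniform limit of distances of continuous Riemannian metrics.*

*Proof.* Fix $\varepsilon>0$. In this proof $C$ denotes absolute constants. The distances to the points of a finite $\varepsilon$-dense set define a map $K:M\to(\mathbb R^P,\|\cdot\|_\infty)$ with
$$d(x,y)-2\varepsilon\le\|K(x)-K(y)\|\le d(x,y).$$
Choose a smooth $f_0$ with $\|f_0-K\|<\varepsilon$, and a smooth metric $g$ for which $f_0$ is $1$-Lipschitz. Then $d\le d_g+4\varepsilon$. Let $V$ be a finite set that is $\varepsilon$-dense for $d_g$.

For each pair $v\ne w$ in $V$, let $\sigma$ be a unit-speed loop that follows a minimizing $d$-geodesic from $v$ to $w$ and back. Approximate these loops, uniformly within $d_g$-distance $\varepsilon$, by disjoint smoothly embedded loops $c$ with the same parameter circles. Mollify each $K\circ\sigma$ to a smooth $1$-Lipschitz loop $k$. We can arrange that $\|f_0\circ c-k\|<2\varepsilon$.

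Let $r$ be the $g$-distance to the union of the loops $c$. Near each loop, let $t(x)$ be the parameter of the nearest point on it. With $\omega$ as above and $s$ small, put
$$f=f_0+\omega(2r/s)\,(k\circ t-f_0),\qquad \Lambda=\max(\|df\|_g,s),\qquad h=\Lambda^2g .$$
Then $\|f-K\|\le3\varepsilon$ and $f$ is $1$-Lipschitz for $h$. Hence $d_h\ge d-8\varepsilon$.

For the upper bound, note three facts, valid for small $s$:

* $\Lambda\le1$ on $\{r\ge s\}$;
* $\Lambda\le C\varepsilon/s$ on $\{r<s\}$;
* each loop $c$ has $h$-speed at most $1$, since $f=k\circ t$ near it.

Fix a tubular radius $s_1\le\varepsilon$ independent of $s$. By general position, any two points $x,y\in\{r\ge s_1\}$ are joined by a path of $g$-length less than $d_g(x,y)+\varepsilon$ that misses the loops. By compactness, for small $s$ all these paths can be chosen in $\{r\ge s\}$. Every other point reaches $\{r\ge s_1\}$ along a radial segment of $h$-length at most $C\varepsilon$. Thus $d_h\le d_g+C\varepsilon$.

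Following the loops now gives $d_h\le d+C\varepsilon$ on $V\times V$, and hence on $M\times M$. ∎

*Proof of Theorem A(2).* A uniform limit of length metrics has approximate midpoints. Since $(M,d)$ is compact, it is then a length space. Conversely, by Lemma 2.3 it suffices to approximate $d_h$ for $h$ continuous Riemannian. Apply part 1 with $\kappa=0$, taking for $g_0$ a large multiple of a metric of positive scalar curvature. ∎

## 3. A local limit theorem

Let $u$ be a smooth map between oriented Riemannian $n$-manifolds. Write $J$ for its signed Jacobian and $|du|$ for the operator norm of its differential. Let $\mathfrak e=\mathfrak e(u)$ be the distance from $du$ to the set of orientation-preserving linear isometries. We write $|A|$ for the volume of a set $A$.

**Theorem 3.1.** *Let $(N,h)$ be a closed Riemannian $n$-manifold and let $\kappa\in C^0(N)$. Let $U\subset N$ be a connected oriented open set with smooth boundary. Let $(X_i,g_i)$ be spin $n$-manifolds without boundary, possibly incomplete or disconnected. Suppose there are smooth maps $u_i:X_i\to U$ and $\zeta_i:X_i\to[0,1]$, and a constant $L\geq 1$, such that:*

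1. *$|du_i|,|d\zeta_i|\le L$, and $u_i:\operatorname{supp}\zeta_i\to U$ is proper;*
2. *$\int_{X_i}\big(\mathfrak e(u_i)+1-\zeta_i\big)\to0$ and $|X_i|\to|U|$;*
3. *$R(g_i)\ge\kappa\circ u_i-o(1)$.*

*Then $R(h)\ge\kappa$ on $U$.*

The proof occupies Sections 3–5. Taking products with a flat torus, we may assume that **$n$ is even and $n\ge4$**.

### Good points

We often drop the index $i$. Let $v$ be a bounded locally Lipschitz function such that $u$ is proper on $\operatorname{supp}v$. Put
$$u_*v(y)=\sum_{u(x)=y}v(x)\operatorname{sign}J(x).$$
For a compactly supported $(n-1)$-form $\alpha$ on $U$, the area formula and Stokes' theorem give $\int_U(u_*v)\,d\alpha=-\int dv\wedge u^*\alpha$. Hence the total variation of $u_*v$ satisfies
$$|D(u_*v)|(U)\le L^{n-1}\int|\nabla v|.\tag{3.1}$$

We only consider $\delta>0$ so small that $\mathfrak e<\delta$ implies $J\ge\frac12$ and $|du|,|du^{-1}|\le2$. Call $y\in U$ *good* if it has exactly one preimage $x$ in $\operatorname{supp}\zeta_i$, and this preimage satisfies $\zeta_i(x)>\frac12$ and $\mathfrak e(x)<\delta$. By properness and the inverse function theorem, the good values form an open set. Let $G_i$ be the set of the corresponding preimages $x$.

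**Lemma 3.2.** *For fixed $\delta$, we have $|U\setminus u_i(G_i)|\to0$ and $|X_i\setminus G_i|\to0$.*

*Proof.* Hypotheses 1 and 2 give $\int|J-1|\to0$. Put $\theta_i=(u_i)_*\min(1,2\zeta_i)$. Its integral tends to $|U|$, and its total variation tends to $0$ by (3.1). The Poincaré inequality on $U$ gives $\theta_i\to1$ in $L^1$.

The multiplicity $\#u_i^{-1}(y)$ is at least $\theta_i(y)$, and its integral is $\int|J|\to|U|$. So it also tends to $1$ in $L^1$. Being integer valued, it equals $1$ outside a set of measure $o(1)$. The image of $\{\mathfrak e\ge\delta\}\cup\{\zeta_i\le\frac12\}$ also has measure $o(1)$. This proves the first claim. The second follows from $|G_i|=\int_{G_i}J+o(1)=|U|+o(1)$. ∎

### Choice of a centre

Suppose, for a contradiction, that $R(h)(o)<\kappa(o)$ at some $o\in U$. Choose $\gamma>0$ and a small $r_0\le1$, with $B(o,3r_0)\subset U$, so that the following hold.

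* For large $i$, $R(g_i)\ge R(h)\circ u_i+4\gamma$ on $u_i^{-1}B(o,2r_0)$.
* The injectivity radius of $N$ exceeds $2r_0$. For every $p\in B(o,r_0)$, the function $f=\frac12d_h(p,\cdot)^2$ satisfies $\frac34h\le\operatorname{Hess}f\le2h$ on $B(p,r_0)$. In particular $3\le\Delta f\le2n$.

Call a constant *uniform* if it depends only on $(N,h)$, $L$, $r_0$ and $\gamma$.

Let $\delta,\varepsilon>0$; they will be chosen in Section 5. Let $\mu_i$ be the push-forward under $u_i$ of the volume measure of $X_i\setminus G_i$. Its total mass tends to $0$. By the weak-type maximal inequality,
$$\big|\{p:\ \mu_i(B(p,r))>\varepsilon r^n\text{ for some }r>0\}\big|\le C\mu_i(N)/\varepsilon\to0 .$$
So for large $i$ there is a good value $p\in B(o,r_0)$ outside this set. Fix such $i$ and $p$, and put
$$X=\{\zeta>0\}\cap u^{-1}B(p,r_0),\qquad\rho=d_h(p,u(\cdot)),\qquad G=G_i\cap X,\qquad Z=X\setminus G .$$
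Then $\rho<1$ on $X$, and $\rho$ vanishes at exactly one point $x_0\in X$. Moreover,
$$|Z\cap\{\rho<r\}|\le\varepsilon r^n\ \text{ for all }r>0,\qquad Z\cap\{\rho<r\}=\emptyset\ \text{ for small }r.\tag{3.2}$$
We write $\Delta f$ also for $(\Delta_hf)\circ u$. Let $H^1_c(X)$ be the space of compactly supported $H^1$ functions.

**Lemma 3.3.** *There are uniform constants $c_0\in(0,1)$ and $C$, and for each $t>0$ a constant $C_t$ depending also on $t$, such that for all $\phi\in H^1_c(X)$,*
$$\int|\nabla\phi|^2+\big(t^2\rho^2-t\Delta f+C_t\mathfrak e\big)\phi^2\ge0,\tag{3.3}$$
$$c_0\int\rho^{-2}\phi^2\le\int|\nabla\phi|^2+C\int_Z\rho^{-2}\phi^2.\tag{3.4}$$
*If $\Omega\subset X$ is open and $v\in H^1_0(\Omega)$ satisfies $0\le v\le1$, then*
$$|\{v=1\}|\le2|Z\cap\Omega|+C\Big(\int|\nabla v|^2\Big)^{n/(n-2)}.\tag{3.5}$$

*Proof.* By density and the ordinary Hardy inequality near $x_0$, we may take $\phi$ smooth. For a vector field $W$ on $B(p,r_0)$, define $\widetilde W$ on $X$ by $\iota_{\widetilde W}\mathrm{vol}_g=u^*(\iota_W\mathrm{vol}_h)$. Then
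$$\operatorname{div}\widetilde W=J\,(\operatorname{div}W)\circ u,\qquad|\widetilde W|\le|du|^{n-1}\,|W|\circ u.$$
Integration by parts gives
$$0\le\int|\nabla\phi+\phi\widetilde W|^2=\int|\nabla\phi|^2+\big(|\widetilde W|^2-\operatorname{div}\widetilde W\big)\phi^2 .$$
Taking $W=t\nabla f$ gives (3.3).

For (3.4), take $W=4^{-n}\nabla f/(2f)$, whose divergence is $4^{-n}(\Delta f-2)/(2f)$. The singularity at $x_0$ contributes no boundary term, since $n>2$. The quantity $\operatorname{div}\widetilde W-|\widetilde W|^2$ is at least $4^{-n-1}\rho^{-2}$ on $G$ and at least $-C\rho^{-2}$ on $Z$. This gives (3.4).

For (3.5), note that $(u_*v)\circ u=v$ on $G$ whenever $v$ has compact support in $X$. By (3.1) and the Sobolev inequality on $B(p,r_0)$,
$$\|v\|_{L^{n/(n-1)}(G)}\le C\int_X|\nabla v| .$$
By approximation, we can apply this to $v^{2(n-1)/(n-2)}$ with $v$ as in the statement. Put $I=\int_Gv^{2n/(n-2)}$ and $z=|Z\cap\Omega|$. Cauchy–Schwarz gives
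$$I^{(n-1)/n}\le C(I+z)^{1/2}\|\nabla v\|_2 .$$
So either $I\le z$ or $I\le C\|\nabla v\|_2^{2n/(n-2)}$. Finally, $|\{v=1\}|\le I+z$. ∎

## 4. Absorbing the bad set

There is no uniform Sobolev inequality on $Z$, so $\int_Z\phi^2$ need not be small compared with $\|\phi\|_{H^1}^2$. The next proposition is a substitute. The function $m$ will be added to the potential of a Dirac operator, where it gains $m^2$ and loses $|\nabla m|+Km/\rho$.

**Proposition 4.1.** *Let $K\geq 1$ and $\eta>0$. There is $\varepsilon_0>0$, depending only on $K$, $\eta$ and uniform constants, with the following property. If (3.2) holds with $\varepsilon\le\varepsilon_0$, then there is a locally Lipschitz function $m\ge0$ on $X$, vanishing near $x_0$, such that for all $\phi\in H^1_c(X)$,*
$$\int\Big(\frac K{\rho^2}1_Z+\frac K\rho m+|\nabla m|-m^2\Big)\phi^2\le\eta\int\Big(|\nabla\phi|^2+\frac{\phi^2}{\rho^2}\Big).\tag{4.1}$$

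*Proof.* For $j\ge0$ let $r_j=2^{-j}$, and set
$$\Omega_j=\{\rho<4r_j\},\qquad A_j=\{r_j/4<\rho<2r_j\},\qquad A_j'=\{r_j/2\le\rho<r_j\}.$$
The sets $A_j'$ partition $X\setminus\{x_0\}$. Each point lies in at most three of the sets $A_j$. Choose Lipschitz functions $\xi_j$ of $\rho$, with values in $[0,1]$, such that $\xi_j=1$ on $A_j'$, $\xi_j=0$ outside $A_j$, and $|\nabla\xi_j|\le4L/r_j$.

Let $\Lambda\ge1$. Its value is fixed in Step 3, independently of $\varepsilon$. For a measurable set $E\subset X$, let $w_j[E]\in H^1_0(\Omega_j)$ be the weak solution of
$$-\Delta w+r_j^{-2}w=\Lambda r_j^{-2}1_E .\tag{4.2}$$
It exists by Lax–Milgram and is $C^1$ in $\Omega_j$ by interior regularity. By the weak maximum principle, it is nonnegative and increases with $E$.

*Step 1: enlarging $Z$.* Define
$$\Theta(E)=\sup_{r>0}\frac{|E\cap\{\rho<r\}|}{r^n},\qquad T(E)=Z\cup\bigcup_{j\geq 0}\big(A_j\cap\{w_j[E]>1\}\big).$$
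Testing (4.2) with $v=\min(w_j[E],1)$ gives $\int|\nabla v|^2\le4^n\Lambda\Theta(E)r_j^{n-2}$. By (3.2) and (3.5),
$$|\{w_j[E]>1\}|\le Cr_j^n\big(\varepsilon+(\Lambda\Theta(E))^{n/(n-2)}\big).$$
The set $A_j$ meets $\{\rho<r\}$ only if $r_j<4r$. Summing over these $j$ gives a uniform $C_*\ge1$ with
$$\Theta(T(E))\le C_*\big(\varepsilon+(\Lambda\Theta(E))^{n/(n-2)}\big).$$

Since $n/(n-2)>1$, for small $\varepsilon$ we have $(2C_*\Lambda\varepsilon)^{n/(n-2)}\le\varepsilon$. Then $T$ preserves the bound $\Theta\le2C_*\varepsilon$. The sets $E_0=Z$, $E_{k+1}=T(E_k)$ increase, so their union $E$ satisfies the same bound.

Write $w_j=w_j[E]$. The functions $w_j[E_k]$ increase with $k$ and converge to $w_j$ in $H^1$. Hence, up to null sets,
$$Z\subset E,\qquad A_j\cap\{w_j>1\}\subset E\quad\text{for every }j.\tag{4.3}$$

For all large $j$, the set $\Omega_j$ lies in $G$, and $u$ maps it diffeomorphically onto $B(p,4r_j)$ with $|du|,|du^{-1}|\le2$. Use $u$ and normal coordinates at $p$, rescaled by $r_j$, as a chart. In this chart $w_j$ is a subsolution, with zero boundary values, of a divergence-form equation with uniform ellipticity constants and right side bounded by $C\Lambda1_E$. The supremum of such a subsolution is at most a uniform constant times the $L^n$ norm of the right side [GT, Theorem 8.16]. Thus $\sup w_j\le C\Lambda\Theta(E)^{1/n}$. For small $\varepsilon$ we conclude that
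$$w_j<1\quad\text{for all large }j.\tag{4.4}$$

*Step 2: the function $m$.* Let $\chi(s)=\min(1,(s-1)_+)$ and $H=4(7K+96L)$. Define
$$m=H\sum_jr_j^{-1}\xi_j^2\,\chi(w_j).$$
By (4.4) the sum is finite. So $m$ is locally Lipschitz and vanishes near $x_0$.

Put $F_j=E\cap A_j\cap\{w_j<2\}$. Using (4.3) and the bound $r_j^{-1}\le2/\rho$ on $A_j$, we get almost everywhere
$$\frac K{\rho^2}1_Z+\frac K\rho m+|\nabla m|\le\frac{H^2}{4\rho^2}1_E+H\sum_jr_j^{-1}\xi_j^2|\nabla w_j|\,1_{F_j}.$$
On $A_j'$, the first term on the right is at most $H^2r_j^{-2}1_E$. This is at most $m^2$ wherever $w_j\ge2$. Therefore
$$\frac K{\rho^2}1_Z+\frac K\rho m+|\nabla m|-m^2\le\Big(\frac{H^2}\Lambda+\frac H{\sqrt\Lambda}\Big)\sum_j\xi_j^2\big(\Lambda r_j^{-2}+|\nabla w_j|^2\big)1_{F_j}.\tag{4.5}$$

*Step 3: integration.* We may take $\phi$ smooth. Put $\phi_j=\xi_j\phi$ and test (4.2) with $\phi_j^2/(1+w_j)$. Young's inequality gives
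$$\int\Big(\frac{\Lambda r_j^{-2}1_E}{1+w_j}+\frac{|\nabla w_j|^2}{2(1+w_j)^2}\Big)\phi_j^2\le\int2|\nabla\phi_j|^2+r_j^{-2}\phi_j^2 .$$
Since $w_j<2$ on $F_j$, there is a uniform $C$ with
$$\int_{F_j}\big(\Lambda r_j^{-2}+|\nabla w_j|^2\big)\xi_j^2\phi^2\le C\int_{A_j}\big(|\nabla\phi|^2+\rho^{-2}\phi^2\big).$$
Fix $\Lambda$ so that $3C(H^2/\Lambda+H/\sqrt\Lambda)\le\eta$. Then fix $\varepsilon_0$ as required in Step 1. Summing over $j$ and using (4.5) proves (4.1). ∎

## 5. The Dirac operator

We use three standard facts, all in [LM].

* The Lichnerowicz formula for twisted Dirac operators.
* The index of the Dirac operator of a closed even-dimensional spin manifold $Y$, twisted by a graded bundle $E^+\oplus E^-$, is $\langle\hat A(Y)\operatorname{ch}(E^+-E^-),[Y]\rangle$.
* Clifford multiplication between the half-spin representations defines the Bott generator of the compactly supported $K$-theory of $\mathbb R^n$. Its Chern character has integral $\pm1$.

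Define
$$\sigma=\min\{1,\ (4\zeta-1)_+,\ (2-4\rho/r_0)_+\}.$$
By properness, $\sigma$ has compact support in $X$. It satisfies $|\nabla\sigma|\le L_1:=4L/r_0$, and
$$\{\sigma<1\}\subset Z\cup\{\rho\ge r_0/4\}.\tag{5.1}$$
In particular $\sigma=1$ near $x_0$.

**Proposition 5.1.** *There are uniform constants $t_0$ and $C_1$, and for each $t\ge t_0$ a constant $C_t$ depending also on $t$, with the following property. For every locally Lipschitz $m\ge0$ on $X$ that vanishes near $x_0$, there is a nonzero $\phi\in H^1_c(X)$ with $\int|\nabla\phi|^2+V\phi^2\le0$, where*
$$V=\gamma+t^2\rho^2-t\Delta f-C_t\mathfrak e-\frac{C_1}{\rho^2}1_{\{\sigma<1\}}+m^2-|\nabla m|-\frac{C_1}\rho m .$$

*Proof. Step 1: a pointwise inequality.* Let $S$ be the spinor bundle of $X$, with grading operator $\Gamma$. Let $E=E^+\oplus E^-$ be the pull-back under $u$ of the spinor bundle of $B(p,r_0)$, with the pulled-back connection. Give $S\otimes E$ the product grading. For $v\in TX$ and $w\in u^*TN$ put
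$$c(v)=(v\,\cdot)\otimes1,\qquad\hat c(w)=\Gamma\otimes(\sqrt{-1}\,w\,\cdot).$$
The operator $c(v)$ is skew-adjoint with square $-|v|^2$. The operator $\hat c(w)$ is self-adjoint with square $|w|^2$. Both are odd, and they anticommute.

For an orthonormal frame $e_a$, write $c_a=c(e_a)$. The twisted Dirac operator $D=\sum c_a\nabla_a$ satisfies
$$D^2=\nabla^*\nabla+\tfrac14R(g)+\mathcal R,\qquad\mathcal R=\tfrac12\sum_{a,b}c_ac_bR^E(e_a,e_b).$$
We claim that for $t\ge t_0$,
$$\mathcal R+t\sum_ac_a\,\hat c\big(\operatorname{Hess}f(du\,e_a)\big)\ge-\tfrac14R(h)\circ u-t\Delta f-C_t\mathfrak e.\tag{5.2}$$

The left side is a polynomial in $du$, and $|du|\le L$. So it suffices to prove (5.2) when $du$ is an isometry. Choose the frame so that the vectors $du\,e_a$ are eigenvectors of $\operatorname{Hess}f$, with eigenvalues $\lambda_a\ge\frac34$. Write $\hat c_a=\hat c(du\,e_a)$.

The operators $P_a=c_a\hat c_a$ are commuting self-adjoint involutions. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of their joint $(-1)$-eigenspace. Then
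$$\sum_a\lambda_aP_a=-\Delta f+\sum_a\lambda_a(1+P_a)\ge-\Delta f+\Pi .$$

The formula for the curvature of a spinor bundle gives
$$\mathcal R=-\tfrac18\sum R^h_{abkl}\,c_ac_b\hat c_k\hat c_l.$$
With the same sign convention, the algebraic identity underlying the Lichnerowicz formula is
$$\tfrac18\sum R^h_{abkl}\,c_ac_bc_kc_l=\tfrac14R(h).$$
If $\Pi\psi=0$, then $\hat c_a\psi=c_a\psi$ for every $a$. It follows that $\hat c_k\hat c_l\psi=c_kc_l\psi$ for $k\ne l$. Hence the self-adjoint operator $\mathcal R+\frac14R(h)$ vanishes on $\ker\Pi$. It is therefore at least $-t_0\Pi$ for a uniform $t_0$. This proves (5.2).

Away from $x_0$, put $\omega=\rho^{-1}\hat c(\nabla f\circ u)$. Then $\omega^2=1$ and $\sum_a|\nabla_a\omega|\le C_2/\rho$, with $C_2$ uniform.

*Step 2: a closed manifold.* Choose a compact smooth domain $Y_0\subset X$ whose interior contains $\operatorname{supp}\sigma$. Let $Y$ be its double, a closed spin manifold. Give $Y$ a smooth metric that agrees with $g$ near $\operatorname{supp}\sigma$ in the first copy of $Y_0$. Extend $\sigma$ by zero to $Y$.

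The bundle $E^+$ is trivial, so it extends to $Y$. Off $x_0$, multiplication by $\sqrt{-1}\,\rho^{-1}\nabla f$ is a unitary isomorphism $E^+\to E^-$. Use it to glue $E^-$ over $\operatorname{int}Y_0$ to a copy of $E^+$ over $Y\setminus\{x_0\}$. This extends $E^-$ to $Y$. It also extends $\omega$ to an odd self-adjoint involution over $Y\setminus\{x_0\}$ that anticommutes with every $c(v)$. Choose unitary connections on $E^\pm$ that agree with the given ones near $\operatorname{supp}\sigma$.

The map $u$ is a diffeomorphism near $x_0$. So $[E^+]-[E^-]$ is, up to sign, the Bott generator supported at $x_0$. Thus the graded operator $D$ on $Y$ has index $\pm1$.

*Step 3: the potential.* Let $b_0\ge0$ be a Lipschitz function on $Y$ equal to $t\rho+m$ near $\operatorname{supp}\sigma$. For $0<s<1$ put
$$\beta=8L_1\Big(\frac1{\max(\sigma,s)}-1\Big),\qquad\Phi=(b_0+\beta)\,\omega .$$
Near $x_0$ we have $\Phi=t\,\hat c(\nabla f\circ u)$. So $\Phi$ is an odd self-adjoint Lipschitz endomorphism on all of $Y$, and $D+\Phi$ also has index $\pm1$. Take an $H^1$ section $\psi_s$ in its kernel with $\|\psi_s\|_2=1$. Expanding $\|(D+\Phi)\psi_s\|_2^2$ gives
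$$0=\int_Y|\nabla\psi_s|^2+\langle Q\psi_s,\psi_s\rangle,\qquad Q=\tfrac14R(g)+\mathcal R+\sum_ac_a\nabla_a\Phi+(b_0+\beta)^2.\tag{5.3}$$

We estimate $Q$ from below. On $\{\sigma>0\}$ we have
$$|\nabla\beta|\le\tfrac18(\beta+8L_1)^2\le\tfrac14\beta^2+16L_1^2,\qquad \frac{C_2}{\rho}\beta\le\tfrac14\beta^2+\frac{C_2^2}{\rho^2} .$$
Both $\beta$ and $\nabla\beta$ vanish almost everywhere on $\{\sigma=1\}$. So there is a uniform $C_1\ge C_2$ with
$$\beta^2-|\nabla\beta|-\frac{C_2}\rho\beta\ge\tfrac12\beta^2-\frac{C_1}{\rho^2}1_{\{\sigma<1\}}.$$
Combine this with (5.2), with $R(g)\ge R(h)\circ u+4\gamma$, and with $(t\rho+m+\beta)^2\ge t^2\rho^2+m^2+\beta^2$. We obtain, almost everywhere on $\{\sigma>0\}$,
$$Q\ge V+\tfrac12\beta^2.$$
The function $V$ is bounded on this set and independent of $s$.

On $\{\sigma=0\}$, the function $\beta$ equals the constant $8L_1(1/s-1)$. So $Q\ge\frac12\beta^2-C'$ almost everywhere there. The constant $C'$ need not be uniform, but it is independent of $s$.

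Let $\bar V$ equal $V$ on $\{\sigma>0\}$ and $-C'$ on $\{\sigma=0\}$. By (5.3) and Kato's inequality, $\phi_s=|\psi_s|$ satisfies
$$\int_Y|\nabla\phi_s|^2+\big(\bar V+\tfrac12\beta^2\big)\phi_s^2\le0 .$$
Thus $\phi_s$ is bounded in $H^1(Y)$, and $\int_{\{\sigma=0\}}\phi_s^2\to0$ as $s\to0$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a function $\phi$ with $\|\phi\|_2=1$. This function vanishes almost everywhere on $\{\sigma=0\}$, so it belongs to $H^1_c(X)$. Lower semicontinuity gives the required inequality. ∎

*Proof of Theorem 3.1.* We choose the parameters in the order $t,\delta,K,\eta,\varepsilon$. Only then do we choose $i$ and $p$ as in Section 3.

Fix $t\ge t_0$ so large that $\theta:=\gamma/(8nt)\le1$ and
$$\theta t^2\rho^2=\frac{\gamma t\rho^2}{8n}\ge\frac{C_1}{\rho^2}\qquad\text{whenever }\rho\ge r_0/4 .$$
Note that $\theta t\Delta f\le\gamma/4$. Take a constant $C_t$ valid in both (3.3) and Proposition 5.1. Fix $\delta$ with $2C_t\delta\le\gamma/4$.

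Let $m$ be as in Proposition 5.1, and let $\phi$ be the function it provides. Subtract $(1-\theta)$ times (3.3) from the inequality satisfied by $\phi$. We have $\mathfrak e<\delta$ on $G$, and $\mathfrak e$ is uniformly bounded on $Z$. Using (5.1), we get
$$\theta\int|\nabla\phi|^2+\frac\gamma2\int\phi^2\le\int\Big(\frac C{\rho^2}1_Z+\frac{C_1}\rho m+|\nabla m|-m^2\Big)\phi^2 .$$
Apply (3.4) to half of the gradient term. With $\eta=c_0\theta/2$, this gives
$$\eta\int\Big(|\nabla\phi|^2+\frac{\phi^2}{\rho^2}\Big)+\frac\gamma2\int\phi^2\le\int\Big(\frac K{\rho^2}1_Z+\frac K\rho m+|\nabla m|-m^2\Big)\phi^2.\tag{5.4}$$
The constants $K$ and $\eta$ do not depend on $\varepsilon$, $i$, $p$ or $m$.

Now take $\varepsilon=\varepsilon_0$ from Proposition 4.1, choose $i$ and $p$, and let $m$ be the function given by that proposition. Then (4.1) and (5.4) force $\phi=0$, a contradiction. ∎

## 6. Proofs of Theorems B and C

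*Proof of Theorem B(b).* Let $U$ be a small geodesic ball. Take $X_i=(U,g_i)$, $u_i=\mathrm{id}$ and $\zeta_i=1$. The differentials $du_i$ are uniformly bounded.

For small $\tau>0$, the set $\{|g_i-h|_h<\tau\}$ has $g_i$-volume at least $\operatorname{Vol}(h)-C\tau-o(1)$. Its complement therefore has $g_i$-volume at most $C\tau+o(1)$. As $\tau$ is arbitrary, hypothesis 2 of Theorem 3.1 holds, and the theorem applies. ∎

In the remaining cases we must construct the maps $u_i$ from distance information. For a function $F$ on a metric space, put
$$\operatorname{lip}F(x)=\inf_{r>0}\operatorname{Lip}\big(F|_{B(x,r)}\big).$$
This is upper semicontinuous in $x$. We use a theorem of Di Marino, Gigli and Pratelli [DGP, Theorem 1.1]: *a bounded real Lipschitz function $F$ on a subset of a metric space has a bounded Lipschitz extension $\bar F$ with $\operatorname{lip}\bar F=\operatorname{lip}F$ at every point of the subset.*

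### Construction of the maps

Suppose that $(N,d_h)$ is a metric subspace of a metric space $W$. Let $\iota_i:M_i\to W$ be $1$-Lipschitz maps from closed Riemannian $n$-manifolds. Assume
$$\limsup|M_i|\le|N|,\qquad\big|\{x\in M_i:\ d_W(\iota_i(x),N)\ge s\}\big|\to0\quad\text{for every }s>0.\tag{6.1}$$

Take a smooth Riemannian isometric embedding $F:N\to\mathbb R^k$, which exists by Nash's theorem. Extend its components to $W$ by [DGP]. On $N$ we have $\sum_a(\operatorname{lip}\bar F^a)^2=n$. By semicontinuity and compactness, for each $\tau>0$ this sum is at most $n+\tau$ on some $s$-neighbourhood of $N$.

Mollify $\bar F\circ\iota_i$ to get smooth maps $F_i$, with uniformly bounded differentials, such that
$$\|F_i-\bar F\circ\iota_i\|_\infty+\|dF_i-d(\bar F\circ\iota_i)\|_{L^1}\to0 .$$
Let $\pi:T\to N$ be the nearest-point projection from a thin tubular neighbourhood $T$ of $F(N)$. Choose $\zeta\in C_c^\infty(T;[0,1])$ equal to $1$ near $F(N)$. On $F_i^{-1}(T)$ put
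$$u_i=\pi\circ F_i,\qquad\zeta_i=\zeta\circ F_i .$$
These maps have uniformly bounded differentials, and $\zeta_i$ has compact support. Since $|d\pi|=1$ on $F(N)$, condition (6.1) gives
$$\int(1-\zeta_i)\to0,\qquad\int\big(|du_i|_{HS}^2-n\big)_+\to0,\tag{6.2}$$
where $|\cdot|_{HS}$ is the Hilbert–Schmidt norm.

Suppose in addition that the Jacobians $J_i$ of $u_i$ satisfy
$$\int\zeta_i\,(\chi\circ u_i)\,J_i\to\int_N\chi\qquad\text{for all }\chi\in C^\infty(N).\tag{6.3}$$
By (6.2) and the arithmetic–geometric mean inequality, $\int(J_i-1)_+\to0$. By (6.1) and (6.3) with $\chi=1$, we have $\liminf\int(J_i-1)\ge0$. Hence $\int|J_i-1|\to0$.

A matrix $A$ with $|A|^2_{HS}\le n$ and $\det A=1$ lies in $SO(n)$. Since the differentials are bounded, compactness gives $\int\mathfrak e(u_i)\to0$. Also, by (6.3), the push-forwards of the volume measures converge weakly to $\mathrm{vol}_h$.

Consequently, for every small geodesic ball $U\subset N$, the sets $X_i=u_i^{-1}(U)$ satisfy hypotheses 1 and 2 of Theorem 3.1. It remains to verify (6.1), (6.3), the spin condition and hypothesis 3 in each setting.

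*Proof of Theorem B(a).* Let $N=(M,h)$ and $M_i=(M,g_i)$. Choose $\varepsilon_i>0$ tending to $0$ with $d_{g_i}\ge d_h-\varepsilon_i$. Give the disjoint union $W$ of $N$ and all the $M_i$ the shortest-chain metric generated by the following steps:

* a step inside $N$ or inside one $M_i$ costs the distance in that space;
* a step between the copies of a point in $N$ and in $M_i$ costs $\varepsilon_i$.

An excursion from $x\in N$ to $y\in N$ through $M_i$ costs at least $2\varepsilon_i+d_{g_i}(x,y)\ge d_h(x,y)$. So $N$ is a metric subspace of $W$, and (6.1) holds.

For large $i$, the map $u_i$ is defined on all of $M$ and $\zeta_i=1$. Moreover $u_i\to\mathrm{id}$ uniformly. Thus $u_i$ is homotopic to the identity, and (6.3) is the degree formula. If $M$ is not orientable, define $J_i$ and $\mathfrak e(u_i)$ by transporting local orientations along the short geodesic from $x$ to $u_i(x)$, and apply the degree formula on the orientation cover.

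For large $i$, the set $X_i=u_i^{-1}(U)$ lies in a slightly larger ball, so it is spin. Hypothesis 3 holds because $\kappa\circ u_i\to\kappa$ uniformly. Theorem 3.1 gives $R(h)\ge\kappa$ on $U$, and $U$ was arbitrary. ∎

*Proof of Theorem C.* By [SW, Theorem 4.2], the manifolds $M_i$ and $N$ have distance-preserving embeddings into one complete metric space $W$, in which their integral currents converge in the flat distance and hence weakly.

Mass on open sets is lower semicontinuous under weak convergence [AK]. So the part of $M_i$ in any open neighbourhood of $N$ has volume at least $|N|-o(1)$. Since $|M_i|\to|N|$, this proves (6.1).

Let $\alpha=\zeta\,\pi^*(\chi\,\mathrm{vol}_h)$, a compactly supported smooth $n$-form on $\mathbb R^k$. Weak convergence of the currents gives
$$\int_{M_i}(\bar F\circ\iota_i)^*\alpha\to\int_NF^*\alpha=\int_N\chi .$$
Replacing $\bar F\circ\iota_i$ by $F_i$ changes the left side by $o(1)$. This proves (6.3).

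The sets $X_i\subset M_i$ are spin, and hypothesis 3 holds by assumption. Theorem 3.1 gives $R(h)\ge\kappa$. ∎

## References

[AK] L. Ambrosio, B. Kirchheim, *Currents in metric spaces*, Acta Math. 185 (2000).

[B] R. Bamler, *A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature*, Math. Res. Lett. 23 (2016).

[C] S. Cecchini, *A long neck principle for Riemannian spin manifolds with positive scalar curvature*, Geom. Funct. Anal. 30 (2020).

[CZ] S. Cecchini, R. Zeidler, *Scalar and mean curvature comparison via the Dirac operator*, Geom. Topol. 28 (2024).

[DGP] S. Di Marino, N. Gigli, A. Pratelli, *Global Lipschitz extension preserving local constants*, arXiv:2007.10011.

[FO] S. Ferry, B. Okun, *Approximating topological metrics by Riemannian metrics*, Proc. Amer. Math. Soc. 123 (1995).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.

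[G1] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).

[G2] M. Gromov, *Four lectures on scalar curvature*, arXiv:1908.10612.

[HZ] S. Hirsch, Y. Zhang, *Stability of Llarull's theorem in all dimensions*, Adv. Math. (2024).

[KX] D. Kazaras, K. Xu, *Codimension 2 drawstrings with scalar curvature lower bounds*, arXiv:2501.09149.

[KS] J. Krandel, P. Sweeney Jr., *A smooth intrinsic flat limit with negative curvature*, arXiv:2406.15332.

[LM] H. B. Lawson, M.-L. Michelsohn, *Spin Geometry*, Princeton University Press, 1989.

[L] M.-C. Lee, *Quantification of scalar curvature under $C^0$ convergence using smoothing*, arXiv:2604.17759.

[LNN] M.-C. Lee, A. Naber, R. Neumayer, *$d_p$ convergence and $\varepsilon$-regularity theorems for entropy and scalar curvature lower bounds*, Geom. Topol. 27 (2023).

[LT] M.-C. Lee, P. M. Topping, *Metric limits of manifolds with positive scalar curvature*, arXiv:2203.01223.

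[Ll] M. Llarull, *Sharp estimates and the Dirac operator*, Math. Ann. 310 (1998).

[MY1] L. Mazurowski, X. Yao, *Scalar curvature under weak limits of manifolds*, arXiv:2605.03136.

[MY2] L. Mazurowski, X. Yao, *Scalar curvature lower bounds and convergence in measure*, arXiv:2609.34141.

[S] C. Sormani, *Conjectures on convergence and scalar curvature*, in Perspectives in Scalar Curvature, World Scientific, 2023.

[SW] C. Sormani, S. Wenger, *The intrinsic flat distance between Riemannian manifolds and other integral current spaces*, J. Differential Geom. 87 (2011).

[W] E. Witten, *Supersymmetry and Morse theory*, J. Differential Geom. 17 (1982).
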